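\documentclass[11pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fP}{\mathfrak P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{Lieb--Robinson bound and infinite-volume dynamics\\ for Coulomb matter}
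\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ordinary matter consists of quantum electrons and nuclei in three dimensions with the unmodified Coulomb interaction. Lieb and Lebowitz proved that its free energy has a thermodynamic limit. We prove that its time evolution has one too. At every positive temperature and all chemical potentials, an evolved local observable is approximated in the Gibbs state, on average over its position, by an observable in a ball whose radius does not depend on the size of the system. Consequently, every translation-averaged limit of Gibbs states carries a dynamics on its own observable algebra and satisfies the KMS condition. No screening, diluteness or charge symmetry is assumed. The proof shows that a failure of locality would allow a feedback protocol to lower the free energy by an extensive amount.
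\end{abstract}

\section{Introduction and main results}

The Schr\"odinger equation of a macroscopic body cannot be solved. Physics works around this with a tacit assumption of \emph{locality}: what happens at a given place within a given time is decided by the particles nearby, however large the sample is. For quantum spin systems this assumption is a theorem, the \emph{Lieb--Robinson bound (LRB)} \cite{LR}. Much of rigorous many-body theory rests on it; see \cite{review}.
\begin{itemize}
\item[(i)] It gives the infinite system a time evolution, for which limits of Gibbs states satisfy the Kubo--Martin--Schwinger (KMS) condition \cite{BR}.
\item[(ii)] It converts spectral gaps into spatial decay, and so underlies the theory of gapped phases and their response.
\item[(iii)] It reduces the simulation of local observables to finite regions.
\end{itemize}

The original proof needs bounded interactions. For lattice bosons this restriction has been removed at the price of bounds that depend on the state \cite{KVS,EL}. In the continuum, dynamics and LRBs were obtained for fermions with an ultraviolet cutoff in the interaction \cite{NT,GNRS,HiLS}. Without a cutoff the dynamics does not even preserve the CAR algebra \cite{Siebert}. Recently, Lemm, Lu and Singh \cite{LLS} proved a state-dependent LRB without cutoff, for one-dimensional fermions with a smooth, repulsive potential of finite range. They name higher dimensions and bosons as the next goal.

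At positive temperature there is also an older route, through limits of time-dependent Green functions. Ruelle \cite{Ruelle} carried it out for dilute gases with short-range forces; see \cite[Section 6.3]{BR}. It produces a Hilbert space with a unitary time evolution. It does not say whether an evolved observable can still be expressed through the local observables at time zero, which is what locality means for the infinite system.

The system one would most like to treat is \emph{ordinary matter}. Its thermodynamics is well understood \cite{DL,LT,LL,HLS}, but its dynamics is out of reach of the methods above. Velocities are unbounded, the attraction is singular, and the tail $1/|x|$ is not integrable, so that no expansion in absolute values can be uniform in the volume.

In this paper we prove an LRB for ordinary matter in thermal equilibrium, and we deduce (i). To our knowledge, neither was known at any temperature or density. Two features of the bound should be stated at the outset.
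\begin{itemize}
\item[(a)] It depends on the state. We use the weighted Hilbert--Schmidt norm of \cite{LLS} for the Gibbs state, averaged over the position of the observable. All positive temperatures are covered, including those of phase transitions. States far from equilibrium are not.
\item[(b)] The radius of the light cone is \emph{independent of the system size}, but the proof does not show how it depends on time and accuracy. We obtain an explicit rate only in a mean-square sense, for functions of the positions.
\end{itemize}

\subsection{Setup}

The electrons are spin-$\frac12$ fermions of charge $-1$, and the nuclei are spinless bosons of charge $z>0$. Both masses are arbitrary. For $X\subset\R^3$, let $\F(X)$ be the tensor product of the fermionic Fock space over $L^2(X;\mathbb C^2)$ and the bosonic Fock space over $L^2(X)$. The number operators are $\N_{\rm e}$, $\N_{\rm n}$ and $\N=\N_{\rm e}+\N_{\rm n}$. On a cube $Q$, with Dirichlet boundary conditions, we set
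\begin{equation}
H_Q=T+V=\sum_i\frac{-\nabla_i^2}{2m_i}+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|},\qquad
K_Q=H_Q-\mu_{\rm e}\N_{\rm e}-\mu_{\rm n}\N_{\rm n}.
\end{equation}
Fix $\beta\in(0,\infty)$ and $\mu_{\rm e},\mu_{\rm n}\in\R$. The Gibbs state is $\gamma_Q=Z_Q^{-1}e^{-\beta K_Q}$. For the container $\Lambda_L=(0,L)^3$ we write $H$, $K$, $Z_L$, $\rho_L$, and $\tau_t(A)=e^{itK}Ae^{-itK}$. We take from \cite{LL} and \cite[Theorems 7 and 8]{HLS} the existence of the pressure: for all $\beta$ and all chemical potentials,
\begin{equation}\label{eq:P}
p=\lim_{L\to\infty}L^{-3}\log Z_L\quad\text{exists and is finite.}
\end{equation}
(In \cite{HLS} spin is omitted only to simplify the notation.)

Let $\fA(X)$ be the algebra of bounded operators on $\F(X)$ that commute with $\N_{\rm e}$ and $\N_{\rm n}$. These algebras increase with $X$ and commute for disjoint sets. With $\B_R$ the open ball of radius $R$ about the origin, the \emph{local observables} are the elements of $\fA=\bigcup_R\fA(\B_R)$. On them, $H$ and $K$ generate the same evolution.

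After a choice of spin axis, a configuration consists of positions $x_i$ and types $\sigma_i\in\{\uparrow,\downarrow,{\rm n}\}$. For functions $F,G$ of the configuration, put
\[
\Gamma(F,G)=\sum_i\frac{\nabla_iF\cdot\nabla_iG}{2m_i},\qquad \Gamma(F)=\Gamma(F,F),\qquad \dot F=i[T,F].
\]
For real $F$ we have $[[H,F],G]=-2\Gamma(F,G)$ and
\begin{equation}\label{eq:kick}
e^{-i\xi F}He^{i\xi F}=H+\xi\dot F+\xi^2\Gamma(F).
\end{equation}

\begin{definition}
A \emph{position observable} in a ball $\B$ is a bounded real function $F$ of the configuration, for some spin axis, with the following properties. It depends only on the particles in a compact subset of $\B$, it is smooth in the positions, $\Gamma(F)$ is bounded, and $|\sum_i\nabla_i^2F/m_i|^2\le C(1+\N_\B)$. Here $\N_\B$ counts the particles in $\B$.
\end{definition}

\begin{example}\label{ex}
For real $f=(f_\sigma)$ with $f_\sigma\in C_c^\infty(\R^3)$, let $n(f)=\sum_if_{\sigma_i}(x_i)$. Let $\zeta=\zeta_0^4$ with $\zeta_0\in C_c^\infty(\R^3;[0,1])$, so that $|\nabla\zeta|^2+|\nabla^2\zeta|^2\le C\zeta$, and let $\varphi\in C_c^\infty(\R;\R)$. If $\zeta=1$ on $\supp f$, the real and imaginary parts of $\varphi(n(\zeta))e^{in(f)}$ are position observables, by the chain rule and Cauchy--Schwarz.
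\end{example}

\subsection{Spatial averages and limit states}

A container is not translation invariant, so we average over positions. For a bounded measurable family $X=(X_x)_{x\in\Lambda_L}$ of operators on $\F(\Lambda_L)$, define
\begin{equation}
\omega_L(X)=\frac1{L^3}\int_{\Lambda_L}\Tr\rho_LX_x\dd x,\qquad
\|X\|_L^2=\frac1{L^3}\int_{\Lambda_L}\|X_x\rho_L^{1/2}\|_2^2\dd x .
\end{equation}
We identify $A\in\fA$ with the family of its translates $A_x$, and we write $A^y$ for the family $x\mapsto A_{x+y}$. A translate that is not supported in $\Lambda_L$ is compressed to $\F(\Lambda_L)$. For $A$ itself this affects a fraction $O(1/L)$ of the positions.

\begin{definition}
A state $\omega$ on $\fA$ is a \emph{limit state} along $L_n\to\infty$ if $\omega_{L_n}\to\omega$ in norm on every $\fA(\B_R)$.
\end{definition}

By Lemma \ref{lem:apriori}, every sequence $L_n\to\infty$ has a subsequence with a limit state. Limit states are translation invariant and locally normal. They need not be unique or ergodic.

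\subsection{Main result}

\begin{theorem}[Lieb--Robinson bound]\label{thm:LR}
Let $A,B\in\fA$ and $t_0,\eps>0$. There are $R$ and $L_0$ such that the following holds for all $L\ge L_0$ and $|t|\le t_0$.
\begin{itemize}
\item[(i)] There is $A'\in\fA(\B_R)$ with $\|A'\|\le\|A\|$ and $\|\tau_t(A)-A'\|_L\le\eps$.
\item[(ii)] $\|[\tau_t(A),B^y]\|_L\le\eps$ for all $y\in\R^3$ with $|y|\ge R$.
\end{itemize}
\end{theorem}

The observable $A'$ may depend on $t$ and $L$. The radius $R$ does not depend on $L$, and (ii) includes separations comparable to $L$.

\begin{theorem}[Infinite-volume dynamics]\label{thm:dyn}
Let $\omega$ be a limit state along $L_n$, with GNS representation $\pi$ and cyclic vector $\Omega$. There is a unique $\sigma$-weakly continuous group of automorphisms $\alpha_t$ of $\pi(\fA)''$ such that
\begin{equation}\label{eq:green}
\lim_{n\to\infty}\omega_{L_n}\bigl(\tau_{t_1}(A_1)\cdots\tau_{t_m}(A_m)\bigr)
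=\bigl\langle\Omega,\alpha_{t_1}(\pi(A_1))\cdots\alpha_{t_m}(\pi(A_m))\Omega\bigr\rangle
\end{equation}
for all $A_1,\dots,A_m\in\fA$ and all times. It commutes with translations, and $\omega$ is a KMS state for $\alpha$ at inverse temperature $\beta$.
\end{theorem}

Thus convergence of the equal-time correlations forces convergence of all multi-time correlations. Choosing some of the times to be zero, one sees that \eqref{eq:green} also describes the evolution after any local perturbation of equilibrium.

\subsection{An explicit rate in mean square}

The following complement uses the symmetrically weighted norm.

\begin{theorem}\label{thm:rate}
Let $F$ be a position observable in $\B_1$ and $\mathcal X=\{x\in\mathbb Z^3:\B_1+x\subset\Lambda_L\}$. Then
\begin{equation}\label{eq:rate}
\int_\R e^{-2\pi|t|/\beta}\sum_{x,y\in\mathcal X}\bigl\|\rho_L^{1/4}[\tau_t(F_x),F_y]\rho_L^{1/4}\bigr\|_2^2\dd t
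\le5\beta^2\|F\|^2\|\Gamma(F)\|\,|\mathcal X|.
\end{equation}
\end{theorem}

In root mean square over $|t|\le t_0$ and over pairs at distance of order $R$, the commutator is therefore $O(e^{\pi t_0/\beta}R^{-3/2})$. The exponent, and the use of analyticity in a strip, come from Maldacena, Shenker and Stanford \cite{MSS}; see \cite{MLD} for rigorous results on random spin and SYK models. The short proof is in Appendix \ref{app:rate} and is not used elsewhere.

\subsection{Proof strategy}

In \cite{LLS} one propagates moments and truncates the Hamiltonian. We do neither, and derive locality from thermodynamics.

The finite-volume evolutions always have a limit on a large algebra $\fM$, which contains the algebra $\fN$ generated by the local observables. We must show that $\fN$ is invariant. Kick the system by $e^{i\xi F}$, where $F$ is a position observable. The Fisher information about $\xi$ contained in $\fM$ is fixed by the $f$-sum rule, whatever the potential. By Petz's theory of sufficient subalgebras \cite{Petz}, the evolution of $F$ stays in $\fN$ if all of this information is already contained in $\fN$.

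Suppose that some of it is not. Then a Maxwell demon who measures a purification of the local state, and applies $e^{\pm i\xi F}$ according to the outcome, extracts more work than the feedback inequality of Sagawa and Ueda \cite{SU} allows in equilibrium. A single demon gains only a bounded amount, which the pressure does not detect. The main point is that a \emph{positive density} of demons can act at once. Their measurements lie in the commutant of $\fN$ and commute with each other, and we show that their information costs are subadditive. Their feedback changes only phases, so it leaves the Coulomb energy exactly unchanged. The free energy then drops by an extensive amount, which contradicts \eqref{eq:P}.

Finally, densities and their time derivatives generate all local observables.

The idea of deriving the KMS condition from thermodynamic stability goes back to Sewell \cite{Sewell}, for lattice systems whose dynamics is already known to exist. Here the dynamics is part of the conclusion.

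\begin{remark}[Where the Coulomb potential is used]
It enters only in Sections \ref{sec:thermo} and \ref{sec:cont}, through \eqref{eq:P} and bounds on the mean energies. The statistics of the nuclei play no role beyond \eqref{eq:P}.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:reduction} introduces the limit algebra, states four propositions, and deduces Theorems \ref{thm:LR} and \ref{thm:dyn} from them. Sections \ref{sec:thermo}--\ref{sec:gen} prove the propositions in order. Appendix \ref{app:rate} proves Theorem \ref{thm:rate}. For modular theory we refer to \cite{BR}. For the relative entropy $S(\cdot\|\cdot)$ we use monotonicity, convexity and lower semicontinuity, as in \cite{OP}.

\section{The limit algebra and proof of the main results}\label{sec:reduction}

\subsection{Definition of the limit algebra}

Fix a limit state $\omega$ along $L_n$ and a free ultrafilter $\U$ on $\mathbb N$. The families $(X_x)$ form the von Neumann algebra $L^\infty(\Lambda_L)\bar\otimes\mathcal B(\F(\Lambda_L))$. On it, $\omega_L$ is a faithful normal state with modular group $s\mapsto\tau_{-\beta s}$. Put $\|X\|^\#_L=\|X\|_L+\|X^*\|_L$. A bounded sequence $(X_n)$ of families is \emph{equicontinuous} if
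\begin{equation}\label{eq:equi}
\lim_{\delta\to0}\,\lim_\U\,\sup_{|t|\le\delta}\|\tau_t(X_n)-X_n\|^\#_{L_n}=0 .
\end{equation}

We use the following result of Ando and Haagerup \cite[Theorem 4.1 and Proposition 4.11]{AH}. \emph{The equicontinuous sequences, modulo those with $\lim_\U\|X_n\|^\#_{L_n}=0$, form a von Neumann algebra $\fM$ under termwise operations, the Ocneanu ultraproduct. The state $\lim_\U\omega_{L_n}$ on $\fM$ is faithful and normal. Its modular group is $s\mapsto\alpha_{-\beta s}$, where $\alpha_t$ acts termwise by $\tau_t$.} In \cite{AH} the sequences are characterized as the $\|\cdot\|^\#$-limits of sequences with bounded modular spectrum. This is equivalent to \eqref{eq:equi}, by Fej\'er means and Bernstein's inequality.

We let $\fM$ act on its GNS space, with cyclic and separating vector $\Omega$, and define $\LL$ by $e^{it\LL}X\Omega=\alpha_t(X)\Omega$. For a von Neumann subalgebra $\fP\subset\fM$, let $\Delta_\fP$ and $J_\fP$ be the modular operator and conjugation on $\overline{\fP\Omega}$. In particular $\Delta_\fM=e^{-\beta\LL}$. Since $\fP\Omega$ is a core for $\Delta_\fP^{1/2}$, we have for $\psi\in\overline{\fP\Omega}$ and $s>0$
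\begin{equation}\label{eq:var}
\langle\psi,(\Delta_\fP+s)^{-1}\psi\rangle=\sup_{X\in\fP}\Bigl(2\operatorname{Re}\langle X\Omega,\psi\rangle-\|X^*\Omega\|^2-s\|X\Omega\|^2\Bigr).
\end{equation}

\begin{definition}
The \emph{Fisher information} of $F=F^*\in\fP$ in $\fP$ is
\begin{equation}\label{eq:I}
\I_\fP(F)=\langle F\Omega,-\log\Delta_\fP\,F\Omega\rangle
=\int_0^\infty\Bigl(\langle F\Omega,(\Delta_\fP+s)^{-1}F\Omega\rangle-\frac{\|F\Omega\|^2}{1+s}\Bigr)\dd s .
\end{equation}
\end{definition}

The negative part of the first expression is finite, because $F\Omega\in D(\Delta_\fP^{1/2})$.

\subsection{Key facts}

For $\Theta\in C_c^\infty(Q;[0,1])$, the \emph{localization} $\phi_\Theta$ of a state $\phi$ is a state on $\F(Q)$. It is obtained by second quantizing the isometry $u\mapsto\Theta u\oplus\sqrt{1-\Theta^2}\,u$ and tracing out the second factor \cite[Appendix]{HLS}. Localization is a channel, and it does not change the state on regions where $\Theta=1$.

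\begin{proposition}[Almost minimal free energy]\label{prop:thermo}
For every $\delta>0$ there are arbitrarily large $\ell$, a cube $Q$, and a function $\Theta\in C_c^\infty(Q;[0,1])$ equal to $1$ on a cube of side $\ell/2$, such that $S(\omega_\Theta\|\gamma_Q)\le\delta\ell^3$.
\end{proposition}

\begin{proposition}[Continuity in time]\label{prop:cont}
For $A\in\fA$ and any $y_n\in\R^3$, the sequence $(A^{y_n})$ is equicontinuous. The choice $y_n=0$ defines a $*$-homomorphism $\pi:\fA\to\fM$, normal on each $\fA(\B_R)$, with $\langle\Omega,\pi(A)\Omega\rangle=\omega(A)$. Every position observable satisfies $\I_\fM(\pi(F))=\beta\omega(\Gamma(F))$.
\end{proposition}

We omit $\pi$ from now on and let $\fN\subset\fM$ be the von Neumann algebra generated by $\fA$. Restricted to $\overline{\fN\Omega}$, it is the GNS von Neumann algebra of $\omega$.

\begin{proposition}[Local sum rule]\label{prop:sum}
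Every position observable satisfies $\I_\fN(F)\ge\beta\omega(\Gamma(F))$.
\end{proposition}

\begin{proposition}[Generation]\label{prop:gen}
An $\alpha$-invariant von Neumann subalgebra $\fP\subset\fM$ that contains all position observables contains $\fN$.
\end{proposition}

\subsection{Proof of the main results from the key facts}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Let $F$ be a position observable. By \eqref{eq:var}, the integrand in \eqref{eq:I} for $\fN$ is at most the one for $\fM$. By Propositions \ref{prop:cont} and \ref{prop:sum}, $\I_\fN(F)\ge\I_\fM(F)$, and the latter is finite. So the integrands agree for all $s>0$.

Now take $\psi=F\Omega$ in \eqref{eq:var} and extend the functional to the form domain of $\Delta_\fM$, which contains that of $\Delta_\fN$. The functional is strictly concave, and the two suprema are equal. Hence so are the maximizers:
\[
(\Delta_\fM+s)^{-1}F\Omega=(\Delta_\fN+s)^{-1}F\Omega\qquad(s>0).
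\]
It follows that $\Delta_\fM^{iu}F\Omega=\Delta_\fN^{iu}F\Omega\in\fN\Omega$ for all real $u$. Since $\Omega$ is separating, $\alpha_t(F)\in\fN$ for all $t$.

Apply Proposition \ref{prop:gen} to $\fP=\{X\in\fM:\alpha_t(X)\in\fN\text{ for all }t\}$. It shows that $\fN$ is $\alpha$-invariant. The restriction of $\alpha$ to $\fN$ satisfies the KMS condition, so it is the rescaled modular group of $\omega$. It is therefore determined by $\omega$ and commutes with translations. By construction of $\fM$, \eqref{eq:green} holds along $\U$. The limit does not depend on $\U$, so the whole sequence converges. Uniqueness follows from \eqref{eq:green} with $m=3$ and $t_1=t_3=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LR}]
If (i) fails, there are $L_n\to\infty$ and $t_n\to t$ such that $\|\tau_{t_n}(A)-A'\|_{L_n}>\eps$ for all $A'\in\fA(\B_n)$ with $\|A'\|\le\|A\|$. Pass to a subsequence with a limit state. We have shown that $\alpha_t(A)\in\fN$. Kaplansky's density theorem gives a local $A'$ with $\|A'\|\le\|A\|$ and $\|(\alpha_t(A)-A')\Omega\|<\eps$. By equicontinuity, $\lim_\U\|\tau_{t_n}(A)-A'\|_{L_n}<\eps$, a contradiction.

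If (ii) fails, it fails along sequences $L_n\to\infty$, $t_n\to t$ and $|y_n|\to\infty$, and we may again assume that there is a limit state. By Proposition \ref{prop:cont}, $(B^{y_n})$ defines an element of $\fM$. It commutes with every local observable, hence with $\alpha_t(A)\in\fN$. Thus $\lim_\U\|[\tau_{t_n}(A),B^{y_n}]\|_{L_n}=0$, again a contradiction.
\end{proof}

\section{Thermodynamic estimates}\label{sec:thermo}

In this section we prove Proposition \ref{prop:thermo}. With $\hat\varrho(k)=\sum_ie_ie^{-ik\cdot x_i}$, define the smoothed field energy
\begin{equation}\label{eq:E}
\mathcal E=\frac12\sum_{i,j}e_ie_j\frac{1-e^{-|x_i-x_j|}}{|x_i-x_j|}=\frac1{4\pi^2}\int\frac{|\hat\varrho(k)|^2}{k^2(1+k^2)}\dd k\ge0 .
\end{equation}
We write $T_\B$ for the Neumann kinetic energy of the particles in a ball $\B$.

\begin{lemma}[Mean energies]\label{lem:apriori}
For $L\ge1$,
\[
\Tr\rho_L(T+\N+\mathcal E)+|\Tr\rho_LV|\le CL^3 .
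\]
Every sequence $L_n\to\infty$ has a subsequence with a limit state $\omega$, and $\omega(T_\B+\N_\B)<\infty$ for every ball $\B$.
\end{lemma}

\begin{proof}
By \eqref{eq:P}, $K\ge-CL^3$ for any chemical potentials. A dilation maps $\frac12T+V$ on $\Lambda_L$ to $2(T+V)$ on $\Lambda_{2L}$. Hence
\begin{equation}\label{eq:stab}
K\ge\tfrac12T+\N-CL^3 .
\end{equation}
Convexity in $\beta$ gives $\frac\beta2\Tr\rho_LK\le\log Z_L(\beta/2)-\log Z_L(\beta)\le CL^3$. This bounds the expectations of $T$ and $\N$, and bounds that of $V$ from above.

Let $V_Y$ be the interaction with $|x|^{-1}$ replaced by $e^{-|x|}|x|^{-1}$. Cut space into cells by an isotropic Poisson process of planes, normalized so that two points at distance $r$ lie in the same cell with probability $e^{-r}$. Then $V_Y$ is the expected sum of the Coulomb energies of the cells.

Baxter's inequality \cite{Baxter} bounds the Coulomb energy of any configuration from below by $-(1+2z)\sum d(x_i)^{-1}$. Here the sum runs over the electrons, and $d$ is the distance to the nearest nucleus. Restricting to a cell only increases $d$, so $V_Y$ obeys the same bound. Since $\int(d^{-1}-1)_+^{5/2}\le C\N_{\rm n}$, the Lieb--Thirring inequality \cite{LT} gives $V_Y\ge-C(T+\N)$. The remaining bounds now follow from
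\[
V=V_Y+\mathcal E-\tfrac12\sum_ie_i^2 .
\]

Averaging over positions gives $\omega_L(T_\B+\N_\B)\le C|\B|$. The operator $T_\B+\N_\B$ has compact resolvent on $\F(\B)$, so the restricted states are relatively compact in norm. A diagonal argument and lower semicontinuity complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thermo}]
We use the sliding method of \cite{CLY,GS}, and control its error by the field energy. Fix $\kappa\in(0,\frac14)$. Choose $\theta\in C_c^\infty((-\kappa,1+\kappa)^3;[0,1])$ with $\theta=1$ on $[\kappa,1-\kappa]^3$ and $\sum_{j\in\mathbb Z^3}\theta^2(\cdot-j)=1$. Put
\[
\Theta=\theta(\cdot/\ell),\qquad Q=\ell(-\kappa,1+\kappa)^3,\qquad h(x)=\int\theta^2(y)\theta^2(x+y)\dd y .
\]
Then $h$ is smooth, even and compactly supported, and $1-6\kappa\le h(0)\le1$.

\emph{Step 1: Localization.}
Let $\Theta_x=\Theta(\cdot-x)$, and let $\Lambda^+$ be the set of $x$ for which $Q+x$ meets $\Lambda_L$. For any offset $u$, the functions $\Theta_x$ with $x\in(u+\ell\mathbb Z^3)\cap\Lambda^+$ form a quadratic partition of unity on $\Lambda_L$. The entropy $S(\rho_L)$ is at most the sum of the entropies of the localized states \cite[Appendix]{HLS}. We sum their energies with the IMS formula and average over $u$. Since $\beta\Tr\rho_LK-S(\rho_L)=-\log Z_L$, this yields
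\begin{equation}\label{eq:slide}
\frac1{\ell^3}\int_{\Lambda^+}S\bigl((\rho_L)_{\Theta_x}\|\gamma_{Q+x}\bigr)\dd x
\le\frac{|\Lambda^+|}{\ell^3}\log Z_Q-\log Z_L+\beta\Tr\rho_L\Bigl(\frac{C_\kappa}{\ell^2}\N+V_\ell-V\Bigr).
\end{equation}
Here $V_\ell$ is the interaction with pair potential $h(x/\ell)/|x|$. By convexity of the relative entropy, the left side is at least $L^3\ell^{-3}S((\omega_L)_\Theta\|\gamma_Q)$.

\emph{Step 2: The Coulomb error.}
Let $w(x)=(h(0)-h(x))/|x|$, a continuous function with $w(0)=0$. Then
\[
V_\ell-V=-(1-h(0))V-\frac12\int\ell^2\hat w(\ell k)\,|\hat\varrho(k)|^2\frac{\dd k}{(2\pi)^3}.
\]
The first term has expectation at most $C\kappa L^3$, by Lemma \ref{lem:apriori}.

The Fourier transform of $h/|x|$ is the convolution of $4\pi/k^2$ with an even Schwartz function of integral $h(0)$. It is bounded and equals $4\pi h(0)/k^2+O(k^{-4})$ at infinity. Hence $\hat w(k)\ge0$ for $|k|\le c_\kappa$, and $|\hat w(k)|\le C_\kappa k^{-2}(1+k^2)^{-1}$ for all $k$. The second term therefore has expectation at most $C_\kappa L^3m_{L,\ell}$, where
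\[
m_{L,\ell}=\frac1{L^3}\int_{|k|\ge c_\kappa/\ell}\frac{\Tr\rho_L|\hat\varrho(k)|^2}{k^2(1+\ell^2k^2)}\dd k .
\]
Summing over $\ell\in\{1,2,4,\dots\}$ under the integral gives $\sum_\ell m_{L,\ell}\le C_\kappa L^{-3}\Tr\rho_L\mathcal E\le C_\kappa$. By Fatou's lemma, $m_\ell=\liminf_nm_{L_n,\ell}$ is summable. In particular it tends to zero along the powers of two.

\emph{Step 3: Limits.}
Divide \eqref{eq:slide} by $L^3$ and let $L=L_n\to\infty$. By lower semicontinuity and \eqref{eq:P},
\[
\ell^{-3}S(\omega_\Theta\|\gamma_Q)\le\ell^{-3}\log Z_Q-p+C\kappa+C_\kappa(\ell^{-2}+m_\ell).
\]
As $\ell\to\infty$ along the powers of two, the right side tends to $((1+2\kappa)^3-1)p+C\kappa$. This is smaller than $\delta$ if $\kappa$ is small.
\end{proof}

\section{Continuity in time}\label{sec:cont}

In this section we prove Proposition \ref{prop:cont}. We first introduce observables whose commutator with $H$ is controlled by Lemma \ref{lem:apriori}.

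Let $\B$ be a ball and $\B^\delta$ its $\delta$-neighborhood. Let $\phi,\phi'\in\F(\B)$ be smooth, compactly supported wave functions with the same definite numbers of electrons and nuclei. Take $\zeta$ as in Example \ref{ex} with $\zeta=1$ on $\B^\delta$, and $\varphi\in C_c^\infty((-1,1);[0,1])$ with $\varphi(0)=1$. We call
\begin{equation}\label{eq:unit}
A=|\phi\rangle\langle\phi'|\otimes\varphi(n(\zeta))\qquad\text{on }\F(\B)\otimes\F(\B^c)
\end{equation}
a \emph{smooth matrix unit} over $\B$. The second factor vanishes whenever a particle lies in $\B^\delta\setminus\B$. As $\supp\zeta$ shrinks to $\overline\B$, the operators $A$ and $A^*$ converge strongly to $|\phi\rangle\langle\phi'|$ and its adjoint.

In the next lemma, commutators are set to zero at the positions $x$ for which the support of $A_x$ is within distance one of the complement of $\Lambda_L$.

\begin{lemma}\label{lem:comm}
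Let $A$ be a position observable or a smooth matrix unit. Then $\|[H,A]\|_L\le C_A$ for all $L\ge1$.
\end{lemma}

\begin{proof}
A position observable $F$ in $\B$ commutes with $V$, and by definition
\begin{equation}\label{eq:Fdot}
\|\dot F\psi\|^2\le C\langle\psi,(1+T_\B+\N_\B)\psi\rangle .
\end{equation}
Average over positions and use Lemma \ref{lem:apriori}.

Now let $A$ be as in \eqref{eq:unit}. It preserves the form domain, because $A\psi$ vanishes when a particle is near $\partial\B$. The commutator has three parts.

The Hamiltonian of the particles in $\B$ contributes a bounded operator. Indeed, it maps $\phi$ and $\phi'$ into $L^2$, as $1/|x|$ is locally square integrable. The Hamiltonian of the particles outside $\B$ contributes $|\phi\rangle\langle\phi'|\otimes[T,\varphi(n(\zeta))]$, which is estimated as in \eqref{eq:Fdot}.

The remaining interaction is $\sum_{x_i\in\B}e_i\Phi_{\rm ext}(x_i)$, where $\Phi_{\rm ext}$ is the potential of the exterior particles. Its value at the center of $\B$ drops out of the commutator, since $\phi$ and $\phi'$ have the same charge. So this part is bounded by $C\sup_\B|\nabla\Phi_{\rm ext}|$, on configurations with a fixed number of particles in $\B$ and none in $\B^\delta\setminus\B$. On these, $\Phi_{\rm ext}$ is harmonic in $\B^\delta$.

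Let $\eta$ be a smooth radial probability density supported in $\B_{\delta/2}$, and let $\Phi$ be the Coulomb potential of all particles, convolved with $\eta$. By the mean value property, $\nabla\Phi_{\rm ext}$ and $\nabla\Phi$ differ on $\B^{\delta/2}$ only by the bounded contribution of the interior particles. Hence
\[
\sup_\B|\nabla\Phi_{\rm ext}|^2\le C\int_{\B^{\delta/2}}|\nabla\Phi_{\rm ext}|^2\le C\Bigl(1+\int_{\B^{\delta/2}}|\nabla\Phi|^2\Bigr).
\]
By \eqref{eq:E}, $\int_{\R^3}|\nabla\Phi|^2\le C_\eta\mathcal E$. Averaging over positions and using Lemma \ref{lem:apriori} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
For $A$ as in Lemma \ref{lem:comm}, stationarity of $\rho_L$ gives
\begin{equation}\label{eq:lip}
\|\tau_t(A)-A\|^\#_L\le C|t|+CL^{-1/2}.
\end{equation}
Since $\omega$ is locally normal, any $A\in\fA$ can be approximated by linear combinations $A'$ of smooth matrix units, in the sense that $\lim_n\|A-A'\|^\#_{L_n}$ is arbitrarily small. So \eqref{eq:equi} holds for all $A\in\fA$. It also holds for $(A^{y_n})$, because
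\[
\|\tau_t(A^y)-A^y\|_L^\#\le\|\tau_t(A)-A\|_L^\#+CL^{-1/2}
\]
uniformly in $y$; translates supported outside the container are scalars. The map $\pi$ is a $*$-homomorphism because the boundary layer is negligible. It is locally normal because $\omega$ is locally normal and $\Omega$ is separating for $\fM$.

For $A$ as in Lemma \ref{lem:comm}, \eqref{eq:lip} shows that $A\Omega\in D(\LL)$. Moreover, for $X=(X_n)\in\fM$,
\begin{equation}\label{eq:weak}
\langle X\Omega,\LL A\Omega\rangle=\lim_\U\omega_{L_n}\bigl(X_n^*[H,A]\bigr).
\end{equation}
To see this, write
\[
\omega_{L_n}\bigl(X_n^*(\tau_t(A)-A)\bigr)=i\int_0^t\omega_{L_n}\bigl(\tau_{-s}(X_n)^*[H,A]\bigr)\dd s+o(1).
\]
Take the limit along $\U$, divide by $t$, and let $t\to0$, using \eqref{eq:equi} and Lemma \ref{lem:comm}.

Finally take $X=A=F$, a position observable. By stationarity, $\Tr\rho_LF[H,F]=\Tr\rho_L\Gamma(F)$ at interior positions. Hence $\I_\fM(F)=\beta\langle F\Omega,\LL F\Omega\rangle=\beta\omega(\Gamma(F))$.
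\end{proof}

\section{Feedback and the local sum rule}\label{sec:feedback}

In this section we prove Proposition \ref{prop:sum}. We work on $\overline{\fN\Omega}$ and abbreviate $\Delta=\Delta_\fN$, $J=J_\fN$. Translations act on this space by unitaries that fix $\Omega$ and commute with $J$.

Fix a position observable $F$ in a ball $\B$. The operator $\dot F$ generates a complete flow on configuration space, so it is self-adjoint and affiliated with $\fA(\B)$. By \eqref{eq:Fdot} and Lemma \ref{lem:apriori}, the vector $\dot F\Omega$ is well defined. Approximating $\dot F$ by its spectral truncations shows that $J\Delta^{1/2}\dot F\Omega=\dot F\Omega$. Let
\[
b(x)=\frac{2x\log x}{x^2-1},
\]
a bounded continuous function on $[0,\infty)$ that vanishes at infinity.

\subsection{The feedback inequality}

\begin{lemma}\label{lem:feedback}
For every $P=P^*\in\fN$ with $\langle\Omega,P\Omega\rangle=0$,
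\begin{equation}\label{eq:feedback}
\beta\langle\dot F\Omega,JP\Omega\rangle\le\beta\omega(\Gamma(F))+\tfrac12\langle P\Omega,b(\Delta)P\Omega\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in $P\Omega$, so we may assume that $P$ is local. Choose $r$ such that $P\in\fA(\B_r)$ and $\B\subset\B_r$, and let $\eps>0$ with $\eps\|P\|<1$. Take $\ell$, $Q$, $\Theta$ from Proposition \ref{prop:thermo}. The region $\{\Theta=1\}$ contains $n\ge c(\ell/r)^3$ disjoint translates of $\B_r$. Let $P_k$ and $F_k$, $1\le k\le n$, be the corresponding translates of $P$ and $F$.

\emph{Step 1: The measurement.}
For $a\in\{\pm1\}^n$, define
\[
E_a=\prod_{k=1}^n\frac{1+a_k\eps P_k}2,\qquad \omega_a(X)=\langle\Omega,XJE_aJ\Omega\rangle\quad(X\in\fN).
\]
The $P_k$ commute, so $E_a\ge0$. Since $JE_aJ\in\fN'$, the $\omega_a$ are positive functionals, and
\begin{equation}\label{eq:moments}
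\sum_a\omega_a=\omega,\qquad \sum_aa_k\,\omega_a(\dot F_k)=\eps\langle\dot F\Omega,JP\Omega\rangle .
\end{equation}
The second identity uses translation invariance. Restricted to $\fA(Q)$, the $\omega_a$ define a joint state of the classical variable $a$ and the quantum system in $Q$. Let $I(a:Q)$ be its mutual information.

\emph{Step 2: The information gained.}
Let $\fN_r$ be the image of $\fA(\B_r)$ in $\fN$, with modular data $\Delta_r,J_r$. We claim that
\begin{equation}\label{eq:info}
I(a:Q)\le n\,\frac{\eps^2}{2(1-\eps\|P\|)}\,\langle P\Omega,b(\Delta_r)P\Omega\rangle .
\end{equation}
By the chain rule, $I(a:Q)\le\sum_kI(a_k:Qa')$, where $a'=(a_1,\dots,a_{k-1})$. Fix $k$ and translate so that the $k$th ball is $\B_r$.

An observable of $Qa'$ is a family $X=(X_{a'})$ in $\fA(Q)$. Let $E_{a'}$ be the product of the first $k-1$ factors of $E_a$, and put
\[
\Xi(X)=\sum_{a'}X_{a'}JE_{a'}J,\qquad E_\pm=\tfrac12(1\pm\eps P).
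\]
The map $\Xi$ is unital and completely positive. The joint state of $a_k$ and $Qa'$ is given by the two functionals $X\mapsto\langle\Omega,\Xi(X)JE_\pm\Omega\rangle$.

The operator $J\Xi(X)J=\sum_{a'}(JX_{a'}J)E_{a'}$ commutes with $\fN_r$. Indeed, $JX_{a'}J\in\fN'$, and $E_{a'}$ is supported in the other balls. Let $q$ be the projection onto $\overline{\fN_r\Omega}$. By Tomita's theorem for $\fN_r$,
\[
qJ\Xi(X)Jq=J_r\Psi(X)J_r
\]
for a normal, unital, completely positive map $\Psi$ with values in $\fN_r$. Since $\Omega$ and $E_\pm\Omega$ lie in the range of $q$,
\[
\langle\Omega,\Xi(X)JE_\pm\Omega\rangle=\langle J\Xi(X)JE_\pm\Omega,\Omega\rangle=\langle\Omega,\Psi(X)J_rE_\pm\Omega\rangle .
\]
The algebra $\fN_r$ is a direct sum of type I factors, on which $\omega$ has a faithful density matrix $\sigma$. The last expression equals $\frac12\Tr\Psi(X)(\sigma\pm\eps D)$ with $D=\sigma^{1/2}P\sigma^{1/2}$, and $\Tr D=0$. Thus the ensemble on $Qa'$ is the image of the ensemble $\sigma\pm\eps D$ under a channel. By monotonicity,
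\[
I(a_k:Qa')\le\tfrac12\sum_\pm S(\sigma\pm\eps D\,\|\,\sigma).
\]

The Hessian of the relative entropy at $\sigma'$ in the direction $D$ is
\[
\int_0^\infty\Tr D(\sigma'+s)^{-1}D(\sigma'+s)^{-1}\dd s .
\]
It is decreasing in $\sigma'$ and homogeneous of degree $-1$. On the segment from $\sigma$ to $\sigma\pm\eps D$ we have $\sigma'\ge(1-\eps\|P\|)\sigma$. At $\sigma'=\sigma$, in an eigenbasis of $\sigma$ with eigenvalues $\lambda_j$, the Hessian equals
\[
\sum_{i,j}|P_{ij}|^2\lambda_i\lambda_j\frac{\log\lambda_i-\log\lambda_j}{\lambda_i-\lambda_j}
=\sum_{i,j}|P_{ij}|^2\lambda_j\,b(\lambda_i/\lambda_j)=\langle P\Omega,b(\Delta_r)P\Omega\rangle .
\]
The first equality is seen by symmetrizing in $i$ and $j$. Taylor's formula now gives \eqref{eq:info}.

\emph{Step 3: The work extracted.}
Write $(\omega_a)_\Theta=p_a\phi_a$, with probabilities $p_a$ and states $\phi_a$ on $\F(Q)$. Then $\sum_ap_a\phi_a=\omega_\Theta$. By Donald's identity \cite{OP} and monotonicity under localization,
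\begin{equation}\label{eq:donald}
\sum_ap_aS(\phi_a\|\gamma_Q)=S(\omega_\Theta\|\gamma_Q)+\sum_ap_aS(\phi_a\|\omega_\Theta)\le\delta\ell^3+I(a:Q).
\end{equation}
In particular each $\phi_a$ has finite energy and entropy.

Apply the feedback $U_a=\exp(-i\eps\sum_ka_kF_k)$. It preserves the entropy, and the $F_k$ have disjoint supports. So \eqref{eq:kick} gives
\[
0\le S(U_a\phi_aU_a^*\|\gamma_Q)=S(\phi_a\|\gamma_Q)+\beta\sum_k\phi_a\bigl(-\eps a_k\dot F_k+\eps^2\Gamma(F_k)\bigr).
\]
The operators on the right are supported where $\Theta=1$. We average over $a$ and use \eqref{eq:moments} and \eqref{eq:donald} to obtain
\begin{equation}\label{eq:work}
\beta n\eps^2\bigl(\langle\dot F\Omega,JP\Omega\rangle-\omega(\Gamma(F))\bigr)\le\delta\ell^3+I(a:Q).
\end{equation}

\emph{Step 4: Limits.}
Insert \eqref{eq:info} into \eqref{eq:work} and divide by $n\eps^2$. Since $\ell^3/n\le Cr^3$, we may let $\delta\to0$ and then $\eps\to0$. This gives \eqref{eq:feedback} with $\Delta_r$ in place of $\Delta$.

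By \eqref{eq:var} and Kaplansky's theorem, $\langle P\Omega,(\Delta_r+s)^{-1}P\Omega\rangle$ increases to $\langle P\Omega,(\Delta+s)^{-1}P\Omega\rangle$ as $r\to\infty$. The functions $(x+s)^{-1}$ span a dense subspace of $C_0([0,\infty))$, which contains $b$. Letting $r\to\infty$ proves the lemma.
\end{proof}

\subsection{Proof of the local sum rule}

\begin{proof}[Proof of Proposition \ref{prop:sum}]
Let $\nu$ be the spectral measure of $\Delta$ in the vector $F\Omega$. The identities $JF\Omega=\Delta^{1/2}F\Omega$ and $J\Delta J=\Delta^{-1}$ give $\int g(1/x)\dd\nu=\int xg(x)\dd\nu$. With $g(x)=\log x/(1+x)$ this shows that $\int\frac{x\log x}{1+x}\dd\nu=0$. Therefore
\begin{equation}\label{eq:sym}
\I_\fN(F)=\int\frac{x-1}{x+1}\log x\dd\nu(x),
\end{equation}
and the integrand is nonnegative.

Let $c\in C_c^\infty(\R;[0,1])$ be even. Smearing $F$ over the modular group of $\fN$ with real Schwartz functions, we obtain self-adjoint $F_c,P\in\fN$ with
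\[
F_c\Omega=c(\log\Delta)F\Omega,\qquad P\Omega=i(\Delta^{-1/2}-\Delta^{1/2})F_c\Omega .
\]
Then $\langle\Omega,P\Omega\rangle=0$. By \eqref{eq:sym},
\[
\tfrac12\langle P\Omega,b(\Delta)P\Omega\rangle=\int c(\log x)^2\,\frac{x-1}{x+1}\log x\dd\nu\le\I_\fN(F).
\]

Next, $JP\Omega=\Delta^{1/2}P\Omega=i(1-\Delta)F_c\Omega$. Both $\dot F\Omega$ and $F_c\Omega$ are fixed by $J\Delta^{1/2}$, so $\langle\dot F\Omega,\Delta F_c\Omega\rangle=\langle F_c\Omega,\dot F\Omega\rangle$. As $c\uparrow1$, we find
\[
\langle\dot F\Omega,JP\Omega\rangle=i\langle\dot F\Omega,F_c\Omega\rangle-i\langle F_c\Omega,\dot F\Omega\rangle\ \longrightarrow\ i\omega([\dot F,F])=2\omega(\Gamma(F)).
\]
Lemma \ref{lem:feedback} now gives $2\beta\omega(\Gamma(F))\le\beta\omega(\Gamma(F))+\I_\fN(F)$, which is the claim.
\end{proof}

\section{From densities to all observables}\label{sec:gen}

\begin{proof}[Proof of Proposition \ref{prop:gen}]
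Let $q$ be the projection onto $\overline{\fP\Omega}$. It commutes with $\fP$ and with $\LL$. By Takesaki's theorem \cite{Takesaki}, there is a conditional expectation $\mathsf E:\fM\to\fP$ with $\mathsf E(X)\Omega=qX\Omega$. Since $\Omega$ is separating, every $X\in\fM$ that commutes with $q$ belongs to $\fP$.

Fix a ball $\B$, a spin axis, and a real $f=(f_\sigma)$ with $f_\sigma\in C_c^\infty(\B)$. By Example \ref{ex}, $U_\lambda=e^{i\lambda n(f)}$ is a strong limit of combinations of position observables, so $U_\lambda\in\fP$. The current $j(f)=i[T,n(f)]$ generates the flow that moves the $i$th particle along the vector field $\nabla f_{\sigma_i}/m_i$. It is essentially self-adjoint on the smooth compactly supported wave functions in $\F(\B)$.

\emph{Step 1: The currents.}
Let $A$ be a smooth matrix unit over $\B$. Then so is $U_\lambda A$, and \eqref{eq:kick} gives
\[
[H,U_\lambda A]=U_\lambda\bigl([H,A]+\lambda j(f)A+\lambda^2\Gamma(n(f))A\bigr).
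\]
Here $j(f)A$ and $\Gamma(n(f))A$ are bounded local observables. By \eqref{eq:weak}, the vector $\psi=A\Omega$ satisfies $U_\lambda\psi\in D(\LL)$ and
\begin{equation}\label{eq:poly}
U_\lambda^*\LL U_\lambda\psi=\LL\psi+\lambda j(f)\psi+\lambda^2\Gamma(n(f))\psi .
\end{equation}
The same holds for $\psi=YA\Omega$ if $Y\in\fM'$ is entire for $e^{it\LL}\cdot e^{-it\LL}$, because $Y$ and $[\LL,Y]$ commute with $\fM$. Let $\mathcal C$ be the span of these vectors.

The space $\mathcal C$ is a core for $j(f)$. Indeed, the representation of $\fA(\B)$ is normal, so the vectors $|\phi\rangle\langle\phi|\,\xi$ span a core, where $\phi$ is as in \eqref{eq:unit} and $\xi$ is arbitrary. We can approximate $\xi$ by vectors $Y\Omega$, and $|\phi\rangle\langle\phi|$ by smooth matrix units. Both approximations converge in graph norm, because $|j(f)\phi\rangle\langle\phi|$ is bounded.

The projection $q$ commutes with $U_\lambda^*\LL U_\lambda$ for every $\lambda$. Comparing the coefficients of $\lambda$ in \eqref{eq:poly}, we get
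\[
\langle j(f)\psi_1,q\psi_2\rangle=\langle q\psi_1,j(f)\psi_2\rangle\qquad(\psi_1,\psi_2\in\mathcal C).
\]
Since $\mathcal C$ is a core, $q$ commutes with $j(f)$. Hence $e^{isj(f)}\in\fP$ for all $s\in\R$.

\emph{Step 2: Irreducibility.}
It remains to show that the operators $e^{in(f)}$ and $e^{ij(f)}$, for all $f$ and all axes, generate $\fA(\B)$ on $\F(\B)$. Let $X$ commute with all of them.

For a fixed axis, the $n(f)$ separate the unordered configurations, so they generate a maximal abelian algebra. Thus $X$ is multiplication by a symmetric function of the configuration. Near a configuration of distinct points, we can choose $f$ to be linear around one point and zero around the others. Commutation with the flows then shows that this function is locally constant almost everywhere.

For given particle numbers, the configurations of distinct points in $\B$ form a connected set. So $X$ is a function of $\N_\uparrow$, $\N_\downarrow$ and $\N_{\rm n}$. It also commutes with the total spin along a perpendicular axis, which connects the sectors with the same value of $\N_\uparrow+\N_\downarrow$. Hence $X$ is a function of $\N_{\rm e}$ and $\N_{\rm n}$.

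By the bicommutant theorem, the operators generate $\fA(\B)$. Therefore $\fA(\B)\subset\fP$ for every ball, and $\fN\subset\fP$.
\end{proof}

\appendix
\section{The mean-square bound}\label{app:rate}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We first take $\beta=1$. Write $\rho=\rho_L$ and $F_x(t)=\tau_t(F_x)$, and let $C(t)$ be the double sum in \eqref{eq:rate}. For $0\le\theta\le\frac12$, define
\[
f(t-i\theta)=\sum_{x,y\in\mathcal X}\Tr\bigl(\rho^{1/2-\theta}F_x(t)\rho^\theta F_y\,\rho^{1/2-\theta}F_x(t)\rho^\theta F_y\bigr).
\]
This function is bounded and continuous on the closed strip, and analytic inside. By cyclicity, $f(t-\frac i2)=\overline{f(t)}$. So $u=\operatorname{Re}f$ has the same values on both edges of the strip.

Put $G=\sum_xF_x\rho^{1/2}F_x$. Expanding the squares gives $C(t)=2\Tr G\tau_t(G)-2u(t)$. The $F_x$ commute, so Cauchy--Schwarz gives $\Tr G\tau_t(G)\le\Tr G^2=u(0)$. Thus $0\le C(t)\le2(u(0)-u(t))$, and the Poisson formula for the strip yields
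\begin{equation}\label{eq:poisson}
u(0)-u(-i\theta)\ge\int_\R\frac{\sin2\pi\theta\,\cosh2\pi t}{\cosh^22\pi t-\cos^22\pi\theta}\,C(t)\dd t .
\end{equation}

By \eqref{eq:stab} and \eqref{eq:Fdot}, $\rho^{1/4}[H,F_x]$ is a Hilbert--Schmidt operator. Hence we may differentiate at $\theta=0$, and
\[
\partial_\theta u(-i\theta)\big|_{\theta=0}
=\sum_{x,y}\Tr\bigl(\rho^{1/2}[[H,F_x],F_y]\rho^{1/2}F_xF_y\bigr)
=-2\sum_{x,y}\Tr\bigl(\rho^{1/2}\Gamma(F_x,F_y)\rho^{1/2}F_xF_y\bigr).
\]
Each of the last traces is at most $\|\Gamma(F)\|\|F\|^2$ in modulus and vanishes unless $|x-y|<2$. Divide \eqref{eq:poisson} by $\theta$, let $\theta\to0$, and use Fatou's lemma. For general $\beta$, we replace $H$ by $\beta H$ and $t$ by $t/\beta$. The result is
\[
\frac\pi{\beta^2}\int_\R\frac{\cosh(2\pi t/\beta)}{\sinh^2(2\pi t/\beta)}\,C(t)\dd t\le27\,\|\Gamma(F)\|\|F\|^2|\mathcal X| .
\]
Since $\cosh s/\sinh^2s\ge2e^{-|s|}$, this implies \eqref{eq:rate}.
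\end{proof}

\end{document}
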